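# The minimax rate for estimating the quadratic Wasserstein cost between smooth densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax exponent for estimating $W_2^2(p,q)$ from $n$ observations of each of two $s$-Hölder densities bounded below on the $d$-dimensional torus. For every $s>0$ it equals
$$\min\Big\{\frac12,\ \frac{4(s+1)}{4s+d},\ \frac{3(3s+2)}{2(3s+d)},\ \frac{2(s+1)^2}{2s+d}\Big\}.$$
All four regimes occur. The bounds match up to constants in the first three and up to logarithms in the fourth. The result improves the best previously known rate by a power of $n$ whenever that rate is slower than $n^{-1/2}$. The estimator is a higher-order influence function estimator of order $\log n$.

## 1. The problem and the results

Fix $s>0$ and $L>1$. Let $\mathcal P$ be the set of probability densities $p$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $p\ge1/L$ and $\|p\|_{C^s}\le L$. For integer $s$, $C^s$ means that the derivatives of order $s-1$ are Lipschitz. We observe independent samples $X_1,\dots,X_n\sim p$ and $Y_1,\dots,Y_n\sim q$. Put
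$$\theta=(p,q),\qquad F(\theta)=W_2^2(p,q),\qquad \mathcal R_n=\inf_{\hat F}\sup_{\theta\in\mathcal P^2}\mathbb E|\hat F-F(\theta)|.$$

### Previous results

Without smoothness, the minimax rate for $d\ge5$ is $n^{-2/d}$ up to logarithms [4, 14]. See [9] for recent refinements.

For smooth densities, the best result I know is due to Manole, Balakrishnan, Niles-Weed and Wasserman [15], who sharpened bounds of Deb, Ghosal and Sen [6]. They show that plug-in estimators on the torus attain
$$n^{-1/2}+n^{-2(s+1)/(2s+d)},\tag{1}$$
and satisfy an efficient central limit theorem when $d<2s+4$.

The second term of (1) is the squared minimax rate for estimating a density in $W_2$ [17]. For $W_1$, Liang [12] showed that estimating the distance is as hard as estimating the densities, up to logarithms. To my knowledge, it was not known whether (1) is optimal for any $s>0$ with $d>2s+4$.

### New results

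For $d\le4$ the rate (1) is already parametric, so we assume $d\ge5$. Define
$$\rho_m=\frac{m(2+ms)}{2ms+(m-1)d}\quad(m\ge2),\qquad \rho_*=\frac{2(s+1)^2}{2s+d},\qquad \delta_m=n^{-\rho_m}.$$

**Theorem 1.** For all large $n$, with constants depending only on $s,d,L$,
$$n^{-1/2}+\delta_2+\delta_3+\frac{n^{-\rho_*}}{(\log n)^{2(s+1)}}\ \lesssim\ \mathcal R_n\ \lesssim\ n^{-1/2}+\delta_2+\delta_3+n^{-\rho_*}(\log n)^{32(s+1)}.$$
The lower bound holds even if $q$ is revealed to the estimator.

Each of $\rho_2,\rho_3,\rho_*$ exceeds $2(s+1)/(2s+d)$. For example, when $d=20$:

| $s$ | $1/2$ | $1$ | $2$ | $3$ |
|---|---|---|---|---|
| exponent in (1) | $1/7$ | $2/11$ | $1/4$ | $4/13$ |
| minimax exponent | $\rho_*=3/14$ | $\rho_3=15/46$ | $\rho_2=3/7$ | $1/2$ |

**Theorem 2.** Let $d_*(s)=\min\{4s+8,\ 6s+6,\ 4s^2+6s+4\}$. If $d<d_*(s)$, there is an estimator such that, for every $\theta\in\mathcal P^2$,
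$$\sqrt n\,(\hat F-F(\theta))\Rightarrow N\big(0,\operatorname{Var}_p\phi+\operatorname{Var}_q\psi\big),$$
where $\phi,\psi$ are the Kantorovich potentials. The variance can be estimated consistently. If $d>d_*(s)$, then $\sqrt n\,\mathcal R_n\to\infty$.

This is the efficient limit of [15]. For $s\ge1$, the range of dimensions doubles, from $d<2s+4$ to $d<4s+8$.

**Corollary 3.**

(a) If $\rho_2\le\min(1/2,\rho_3)$ and $\rho_2<\rho_*$, the minimax rate for $W_2$ itself is $n^{-2(s+1)/(4s+d)}$.

(b) For $s\le1$, Theorem 1 also holds on $[0,1]^d$ with the Euclidean cost.

I do not determine the power of the logarithm in the fourth regime. The estimator uses $s$ and $L$, and I make no claim about its computational cost.

### Method and credit

The construction follows an idea of Liu, Mukherjee, Newey and Robins [13]. They expand an inverse Gram matrix around a pilot estimate, estimate each term without bias on fresh data, and let the order grow like $\log n$. The pilot then needs only a logarithmically small relative error, in the norm that governs the expansion.

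We apply this to the inverse of the Monge–Ampère operator. The main analytic step shows that, at frequencies up to $\lambda$, the expansion converges on a ball of radius nearly $1/\lambda$ in a *negative* Sobolev norm.

Truncating multilinear terms by frequency goes back to Kerkyacharian and Picard [10] and Robins et al. [18]; see also [1]. Sample-split Taylor estimators are studied in [3]. The linearized Monge–Ampère equation is used in [2, 16]. The lower bounds use moment-matching priors, as in [11].

## 2. Notation and standard facts

Fix $0<\alpha<\min(s,1)$ and a large constant $L'$. Let $\mathcal D$ be the convex set of pairs of densities that are at least $1/L'$ and have $C^\alpha$ norm at most $L'$. For pairs of functions or measures, $\langle\cdot,\cdot\rangle$ is the sum of the two integrals.

**Transport.** We use the following results of Cordero-Erausquin [5] and Caffarelli; see [16, Theorem 1]. For positive $C^\alpha$ densities $p,q$ there is a unique mean-zero periodic $u=u_{p,q}$ such that $|x|^2/2+u$ is convex and $T=\mathrm{id}+\nabla u$ pushes $p$ to $q$. This map is optimal, and
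$$q(T)\det DT=p.$$
Uniformly on $\mathcal D$, we have $\|u\|_{C^{2,\alpha}}\le C$ and $C^{-1}I\le DT\le CI$.

Up to additive constants, the Kantorovich potentials are $\Phi(\theta)=-2(u_{p,q},u_{q,p})$. Duality gives
$$\langle\Phi(\theta),\theta'-\theta\rangle\le F(\theta')-F(\theta)\le\langle\Phi(\theta'),\theta'-\theta\rangle.\tag{2}$$
By Arzelà–Ascoli and uniqueness, $\Phi$ is continuous on $\mathcal D$ for uniform convergence.

**Elliptic estimates** [7, 8]. Let $A$ be symmetric, uniformly elliptic and bounded in $C^\alpha$. Let $\mathcal LG$ be the mean-zero solution $v$ of $\operatorname{div}(A\nabla v)=\operatorname{div}G$. For $1<r<\infty$,
$$\|\nabla\mathcal LG\|_r\lesssim\|G\|_r,\qquad \|D^2v\|_r\lesssim\|A:D^2v\|_r+\|v\|_r.\tag{3}$$
If $v=\mathcal LG$ and $B$ is a ball with centre $x$ and radius $\varrho\le1/4$, then
$$|\nabla v(x)|\lesssim\varrho^{-d/2}\|\nabla v\|_{L^2(B)}+\|G\|_{L^\infty(B)}+\varrho^\alpha[G]_{\alpha,B}.\tag{4}$$
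We also use the interior Schauder estimate for equations in nondivergence form.

**Trigonometric polynomials.** Let $V_\lambda$ be the space of pairs of real mean-zero trigonometric polynomials with frequencies $|k|\le\lambda$. Put $\mathcal D_\lambda=\mathcal D\cap((1,1)+V_\lambda)$. For a mean-zero pair $h=(f,g)$, write
$$(\mathbf f,\mathbf g)=\nabla\Delta^{-1}h,\qquad |h|_r=\|\nabla\Delta^{-1}h\|_{L^r}.$$
Then $|\langle h,\Psi\rangle|\le|h|_r\|\nabla\Psi\|_{r'}$ for conjugate exponents.

For a trigonometric polynomial of degree at most $\lambda$, each derivative costs a factor $O(\lambda)$ in every $L^r$ (Bernstein). Consequently its supremum is at most twice its maximum on a grid of $O(\lambda^d)$ points.

## 3. Derivatives of the cost of all orders

**Proposition 4.** Let $\lambda\ge2$ and $\theta\in\mathcal D_\lambda$. The map $h\mapsto\Phi(\theta+h)\in C^{2,\alpha}$ extends holomorphically to
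$$\{h\in V_\lambda\otimes\mathbb C:\ |h|_\infty<r_\lambda\},\qquad r_\lambda=\frac c{\lambda\log^2\lambda}.$$
For $h$ in this ball and $h_1,h_2\in V_\lambda$,
$$\|\nabla D\Phi(\theta+h)[h_1]\|_2\le C|h_1|_2,\tag{5}$$
$$\|\nabla D^2\Phi(\theta)[h_1,h_2]\|_r\le C\lambda|h_1|_{r_1}|h_2|_4,\tag{6}$$
where $(r,r_1)$ is $(2,4)$ or $(4/3,2)$. The constants do not depend on $\lambda$ or $\theta$.

*Proof.* By symmetry it suffices to treat $u_{p,q}$. Let $T$ be the optimal map at $\theta$, and put
$$A=q(T)\operatorname{adj}DT=p\,(DT)^{-1}.$$
This matrix is smooth, and it is uniformly elliptic and bounded in $C^\alpha$ with constants independent of $\lambda$.

We use the scaled Banach algebra norm $[\![w]\!]=\|w\|_\infty+\lambda^{-\alpha}[w]_\alpha$. Let $\mathsf X$ be the space of complex mean-zero $v\in C^{2,\alpha}$. Let $\mathsf Y$ be the space of complex fields $G\in C^\alpha$ with $\operatorname{div}G\in C^\alpha$. Their norms are
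$$\|v\|_{\mathsf X}=[\![\nabla v]\!]+\lambda^{-1}[\![D^2v]\!],\qquad \|G\|_{\mathsf Y}=[\![G]\!]+\lambda^{-1}[\![\operatorname{div}G]\!].$$

*Step 1: the linear estimate.* We claim that
$$\|\mathcal LG\|_{\mathsf X}\le C\log\lambda\,\|G\|_{\mathsf Y}.\tag{7}$$
Fix $x$. A dyadic partition of unity splits $G$ into $O(\log\lambda)$ pieces $G_k$. The piece $G_0$ is supported within distance $2/\lambda$ of $x$, and $[\![G_0]\!]\lesssim[\![G]\!]$. For $k\ge1$, $G_k$ is supported at distance $\asymp2^k/\lambda$ from $x$.

By (3), $\|\nabla\mathcal LG_k\|_2\lesssim(2^k/\lambda)^{d/2}\|G\|_\infty$. Apply (4) on a ball of radius $c2^k/\lambda$, on which $G_k$ vanishes if $k\ge1$. This gives $|\nabla\mathcal LG_k(x)|\lesssim[\![G]\!]$. Summing, $v=\mathcal LG$ satisfies $\|\nabla v\|_\infty\lesssim\log\lambda\,[\![G]\!]$.

The Piola identity $\sum_i\partial_i(\operatorname{adj}DT)_{ij}=0$ gives
$$\operatorname{div}(A\nabla v)=A:D^2v+\mathbf b\cdot\nabla v,\qquad \mathbf b=\det(DT)\,(\nabla q)(T),\qquad [\![\mathbf b]\!]\lesssim\lambda.\tag{8}$$
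Rescale a ball of radius $c/\lambda$ around $x$ to unit size, and apply the Schauder estimate to $v-v(x)$. We obtain $\|v\|_{\mathsf X}\lesssim\|\nabla v\|_\infty+\lambda^{-1}[\![\operatorname{div}G]\!]$, which proves (7).

*Step 2: the equation in divergence form.* For a trigonometric polynomial $w$ of degree at most $\lambda$,
$$w(T+\nabla v)=\sum_{\nu\in\mathbb N^d}\frac{(\partial^\nu w)(T)\,(\nabla v)^\nu}{\nu!}.$$
By Bernstein's inequality, this is an entire function of $v\in\mathsf X$ with values in $C^\alpha$. Since $T$ is bi-Lipschitz, for $\|v\|_{\mathsf X}\le1/\lambda$ the series gives
$$[\![w(T+\nabla v)]\!]\lesssim\|w\|_\infty,\qquad\|w(T+\nabla v)\|_r\lesssim\|w\|_r.\tag{9}$$

For $h=(f,g)$ and $T_t=T+t\nabla v$, define
$$\mathcal N(v,h)=\int_0^1q(T_t)\operatorname{adj}(DT_t)\nabla v\,dt+\operatorname{adj}(DT_1)\,\mathbf g(T_1)-\mathbf f.$$
By the Piola identity, the integrand has divergence $\partial_t[q(T_t)\det DT_t]$, and the second term has divergence $g(T_1)\det DT_1$. These identities hold for smooth $v$, and in distributions for $v\in C^2$ by approximation. Hence
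$$\operatorname{div}\mathcal N(v,h)=(q+g)(T_1)\det DT_1-(p+f).\tag{10}$$

So $\mathcal N$ is holomorphic with values in $\mathsf Y$. By (9), (10) and $\|h\|_\infty\lesssim\lambda|h|_\infty$, we have $\|\mathcal N\|_{\mathsf Y}\lesssim1/\lambda$ whenever $\|v\|_{\mathsf X},|h|_\infty\le1/\lambda$. On the ball of half this radius, Cauchy's estimates give
$$\|D\mathcal N\|\lesssim1,\qquad\|D^2\mathcal N\|\lesssim\lambda.$$
Also $\mathcal N(0,0)=0$ and $\partial_v\mathcal N(0,0)v=A\nabla v$.

*Step 3: solving the equation.* The equation $\operatorname{div}\mathcal N(v,h)=0$ is equivalent to
$$v=\Gamma_h(v):=-\mathcal L\big(\mathcal N(v,h)-A\nabla v\big).$$
Let $\varrho=c_1/(\lambda\log\lambda)$ with $c_1$ small. For $\|v\|_{\mathsf X},|h|_\infty\le\varrho$, Steps 1 and 2 give
$$\|D\Gamma_h(v)\|\le C\lambda\varrho\log\lambda\le\tfrac12,\qquad \|\Gamma_h(0)\|_{\mathsf X}\le C\log\lambda\,|h|_\infty.$$
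Thus, for $|h|_\infty<r_\lambda$ with $c$ small, $\Gamma_h$ is a contraction of the ball of radius $\varrho$. Its fixed point $v(h)$ is a uniform limit of holomorphic iterates, so it is holomorphic.

For real $h$, the function $v(h)$ is real, and $\|D^2v(h)\|_\infty$ and $\|h\|_\infty$ are small. So $|x|^2/2+u+v(h)$ is uniformly convex and the perturbed densities are positive. By (10) and uniqueness, $u+v(h)=u_{p+f,q+g}$.

*Step 4: proof of (5).* Let $\tilde T=T+\nabla v(h)$ and $v_1=Dv(h)[h_1]$. Differentiating the equation gives
$$\operatorname{div}\big(\tilde A\nabla v_1+\operatorname{adj}(D\tilde T)\mathbf g_1(\tilde T)-\mathbf f_1\big)=0,\qquad\tilde A=(q+g)(\tilde T)\operatorname{adj}D\tilde T.$$
We have $\|\tilde A-A\|_\infty\lesssim\lambda\varrho$. Hence $\operatorname{Re}(\bar\xi\cdot\tilde A\xi)\gtrsim|\xi|^2$ if $c_1$ is small. Testing against $\bar v_1$ and using (9) proves (5).

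*Step 5: proof of (6).* Now take $h=0$ and $v_i=Dv(0)[h_i]$. The last equation and (3) give $\|\nabla v_i\|_r\lesssim|h_i|_r$ for $r=2,4$. By (8),
$$A:D^2v_i=f_i-g_i(T)\det DT-\mathbf b\cdot\nabla v_i,$$
so (3) also gives $\|D^2v_i\|_r\lesssim\lambda|h_i|_r$. Therefore
$$E_i=|\nabla v_i|+\lambda^{-1}|D^2v_i|+|\mathbf g_i(T)|+\lambda^{-1}|(D\mathbf g_i)(T)|$$
satisfies $\|E_i\|_r\lesssim|h_i|_r$. Differentiating the equation twice gives
$$D^2v(0)[h_1,h_2]=-\mathcal L\,D^2\mathcal N(0,0)[(v_1,h_1),(v_2,h_2)].$$
By the definition of $\mathcal N$, the field on the right is bounded pointwise by $C\lambda E_1E_2$. Now use (3) and Hölder's inequality. ∎

Let $\theta\in\mathcal D_\lambda$. For each $\mu\ge\lambda$, Proposition 4 and (2) show that $F$ is smooth near $\theta$ in $\theta+V_\mu$, with derivative $\Phi$. So $B_m=D^mF(\theta)$ is a symmetric form on trigonometric polynomials of any degree, and
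$$B_m(h_1,\dots,h_m)=\langle h_1,D^{m-1}\Phi(\theta)[h_2,\dots,h_m]\rangle.$$

**Corollary 5.** Let $m\ge2$, $\theta\in\mathcal D_\lambda$ and $h_2,\dots,h_m\in V_\lambda$. Let $h_1$ have arbitrary degree. For every $1\le j\le m$,
$$|B_m(h_1,\dots,h_m)|\le(Cm\log^2\lambda)^m\,\lambda^{m-2}\,|h_j|_2\prod_{i\ne j}|h_i|_\infty.\tag{11}$$
For $m=2,3$ we also have
$$|B_m(h_1,\dots,h_m)|\le C\lambda^{m-2}\,|h_j|_2\prod_{i\ne j}|h_i|_4.\tag{12}$$

*Proof.* Let $j\ge2$. By (5), the holomorphic function
$$z\mapsto\Big\langle h_1,D\Phi\Big(\theta+\sum_{i\ne1,j}z_ih_i\Big)[h_j]\Big\rangle$$
is bounded by $C|h_1|_2|h_j|_2$ on the polydisc $|z_i|\le r_\lambda/(m|h_i|_\infty)$. Cauchy's formula gives (11) with $L^2$ norms in both slots $1$ and $j$. This also covers $j=1$. The bound (12) follows from (5), (6) and Hölder's inequality. ∎

These bounds depend only on the *second largest* frequency among the arguments.

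## 4. The estimator and the upper bound

### 4.1 Construction

Assume $n$ is even, discarding an observation if necessary. Put
$$\ell=\log n,\qquad M=\lceil\ell\rceil,\qquad\Lambda=n^{1/(2s+d)},\qquad K_m=n^{m/(2ms+(m-1)d)}.$$
Then $\delta_m=K_m^{-2-ms}$. The *levels* are $\Lambda,2\Lambda,4\Lambda,\dots,\Lambda_+$, where $\Lambda_+\in[n,2n)$. There are $O(\ell)$ of them. Let $K$ be the largest level satisfying
$$K\le\min\{K_2,\ \Lambda^{1+s}\ell^{-16}\}.$$
Then
$$K^{-2-2s}\asymp\delta_2+n^{-\rho_*}\ell^{32(s+1)}.\tag{13}$$

Let $S_\lambda$ be the Fourier multiplier $\chi(k/\lambda)$. Here $\chi:\mathbb R^d\to[0,1]$ is smooth and even, equals $1$ on $|\xi|\le1/2$, and vanishes on $|\xi|\ge1$. Put $P_\Lambda=S_\Lambda$, and $P_\lambda=S_\lambda-S_{\lambda/2}$ for levels $\lambda>\Lambda$.

Split both samples in half. Let $\hat\theta$ be $S_\Lambda$ applied to the pair of empirical measures of the first halves. Let $\theta_n$ be the pair of empirical measures of the second halves. From now on $B_m=D^mF(\hat\theta)$. Define
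$$h_\lambda=P_\lambda\theta-\mathbf 1_{\{\lambda=\Lambda\}}\hat\theta\in V_\lambda.$$

For each $m\le M$, divide the second halves into $m$ disjoint groups of size $\lfloor n/(2m)\rfloor$. Let $\hat h^{m,i}_\lambda$ be $h_\lambda$ with $\theta$ replaced by the empirical pair of group $i$. Given $\hat\theta$, these are unbiased for $h_\lambda$ and independent across $i$.

The sizes of the signal and the noise at level $\lambda$ are
$$a(\lambda)=\lambda^{-1-s},\qquad b(\lambda)=n^{-1/2}\lambda^{d/2-1}.$$
We have $a(\lambda)\le b(\lambda)$ at all levels, with equality at $\Lambda$. For a tuple $\boldsymbol\lambda$ of $m\ge2$ levels, arranged so that $\lambda_1\ge\dots\ge\lambda_m$, put
$$\beta(\boldsymbol\lambda)=\lambda_2^{m-2}\prod_{i=1}^ma(\lambda_i),\qquad\sigma(\boldsymbol\lambda)=\frac{\lambda_2^{m-2}}{\sqrt n\,\lambda_1}\prod_{i=2}^mb(\lambda_i).$$
Extend both symmetrically. They will bound the error from omitting a term and from estimating it, respectively.

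Let $\mathcal A_m$ be the set of ordered $m$-tuples of levels with at most one entry above $K$. Define
$$\tilde F=F(\hat\theta)+\langle\Phi(\hat\theta),\theta_n-\hat\theta\rangle+\sum_{m=2}^M\frac1{m!}\sum_{\substack{\boldsymbol\lambda\in\mathcal A_m\\ \sigma(\boldsymbol\lambda)\le\beta(\boldsymbol\lambda)}}B_m\big(\hat h^{m,1}_{\lambda_1},\dots,\hat h^{m,m}_{\lambda_m}\big)$$
if $\hat\theta\in\mathcal D$, and $\tilde F=0$ otherwise. For Theorem 1, the estimator is $\tilde F$ clipped to $[0,d/4]$.

### 4.2 The pilot

Standard Littlewood–Paley bounds give $\|S_\lambda\theta\|_{C^\alpha}\lesssim1$ and $\|S_\lambda\theta-\theta\|_\infty\lesssim\lambda^{-s}$. They also give $|h_\lambda|_\infty\lesssim a(\lambda)$ for $\lambda>\Lambda$. Choose $L'$ so that, for large $\lambda$, both components of $S_\lambda\theta$ exceed $2/L'$ and have $C^\alpha$ norm below $L'/2$.

The convolution kernel of $\nabla\Delta^{-1}P_\lambda$ has Fourier coefficients $O(1/|k|)$ on $0<|k|\le\lambda$. Therefore
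$$\text{its squared $L^2$ norm is }O(\lambda^{d-2}),\qquad\text{and its supremum is }O(\lambda^{d-1}).\tag{14}$$
Bernstein's concentration inequality gives, for each $x$ and $t\ge1$,
$$\mathbb P\big(|\nabla\Delta^{-1}h_\Lambda(x)|>Ct\,a(\Lambda)\big)\le Ce^{-t}.$$

Hence $Z=1+|h_\Lambda|_4/a(\Lambda)$ satisfies $\mathbb EZ^4\lesssim1$. A union bound over a grid shows that
$$\mathcal E=\{|h_\Lambda|_\infty\le C\ell\,a(\Lambda)\}$$
has probability at least $1-1/n$. On $\mathcal E$ we have $\|h_\Lambda\|_{C^\alpha}\lesssim\ell\Lambda^{\alpha-s}\to0$, so $\hat\theta\in\mathcal D_\Lambda$.

In §4.3 and §4.4 we condition on a pilot in $\mathcal E$.

### 4.3 Expansion of the target

Write $B_m(h_{\boldsymbol\lambda})=B_m(h_{\lambda_1},\dots,h_{\lambda_m})$. For $\boldsymbol\lambda\in\mathcal A_m$, (11) and $Ka(\Lambda)\le\ell^{-16}$ give
$$|B_m(h_{\boldsymbol\lambda})|\le(Cm\ell^3)^m\beta(\boldsymbol\lambda),\qquad\beta(\boldsymbol\lambda)\le a(\Lambda)^2\ell^{-16(m-2)}.\tag{15}$$

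**Lemma 6.**
$$F(\theta)=F(\hat\theta)+\langle\Phi(\hat\theta),\theta-\hat\theta\rangle+\sum_{m=2}^M\frac1{m!}\sum_{\boldsymbol\lambda\in\mathcal A_m}B_m(h_{\boldsymbol\lambda})+O(K^{-2-2s}+n^{-1}).$$

*Proof.* We have $|\theta-S_{\Lambda_+}\theta|_2\lesssim1/n$. By (2), replacing $\theta$ by $S_{\Lambda_+}\theta$ changes $F(\theta)$ and the linear term by $O(1/n)$.

Write $S_{\Lambda_+}\theta=\hat\theta+h+h^+$, where $h=\sum_{\lambda\le K}h_\lambda$ and $h^+=\sum_{\lambda>K}h_\lambda$. The segment from $\hat\theta+h=S_K\theta$ to $S_{\Lambda_+}\theta$ lies in $\mathcal D_{\Lambda_+}$. Applying (12) with $m=2$ along this segment gives
$$F(S_{\Lambda_+}\theta)=F(\hat\theta+h)+\langle\Phi(\hat\theta+h),h^+\rangle+O(K^{-2-2s}).$$

Next, $|h|_\infty\lesssim\ell a(\Lambda)\le\ell^{-15}/K=o(r_K)$. By Proposition 4, the two main terms equal their Taylor series in $h$, whose sum is
$$F(\hat\theta)+\sum_{m\ge1}\frac{B_m(h,\dots,h)+mB_m(h^+,h,\dots,h)}{m!}.$$
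For $m\ge2$ the numerator is $\sum_{\mathcal A_m}B_m(h_{\boldsymbol\lambda})$. By (15), $|\mathcal A_m|\le(C\ell)^m$ and $m^m\le e^mm!$, the terms with $m>M$ total at most
$$\sum_{m>M}(C\ell^4)^m\ell^{-16(m-2)}\le1/n.\qquad∎$$

### 4.4 The error of one term

Put $\kappa_m=CZ^3$ for $m=2,3$, and $\kappa_m=\ell^{5m}$ for $4\le m\le M$.

**Lemma 7.** For $2\le m\le M$ and $\boldsymbol\lambda\in\mathcal A_m$, we have $|B_m(h_{\boldsymbol\lambda})|\le\kappa_m\beta$. The statistic $B_m(\hat h^{m,1}_{\lambda_1},\dots,\hat h^{m,m}_{\lambda_m})$ has mean $B_m(h_{\boldsymbol\lambda})$ and standard deviation at most
$$\kappa_m\big(\sigma+n^{-1/2}\beta/a(\Lambda)\big).$$

*Proof.* The first claim follows from (12) and (15). The mean follows from independence.

For the variance, arrange that $\lambda_1\ge\dots\ge\lambda_m$, and put $\varepsilon_i=\hat h^{m,i}_{\lambda_i}-h_{\lambda_i}$. The centred statistic is a sum over nonempty $S\subset\{1,\dots,m\}$ of terms that have $\varepsilon_i$ in the slots of $S$ and $h_{\lambda_i}$ elsewhere. Fix $S$ and let $j=\min S$.

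By independence and multilinearity, the second moment of this term depends on the $\varepsilon_i$ only through their covariances. We may therefore replace them by independent centred Gaussian vectors with the same covariances. By (14), their fields $\nabla\Delta^{-1}\varepsilon_i$ have pointwise variance $O(m\,b(\lambda_i)^2)$. Gaussian moment bounds and the maximal inequality on a grid give
$$\mathbb E|\varepsilon_i|_4^2\lesssim m\,b(\lambda_i)^2,\qquad\mathbb E|\varepsilon_i|_\infty^2\lesssim m\ell\,b(\lambda_i)^2.\tag{16}$$

Condition on all slots except $j$. By Corollary 5 with $\lambda=\lambda_2$, the term is a linear functional of $\varepsilon_j$ bounded by $H|\varepsilon_j|_2$. Here $H$ is the product of the remaining factors in (12) if $m\le3$, and in (11) otherwise. The functional equals $\langle\zeta,\varepsilon_j\rangle$ for some $\zeta\in V_{\lambda_j}$ with $\|\nabla\zeta\|_2\le H$. Since $p,q\le L$, its second moment is at most
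$$\frac{Cm}n\|P_{\lambda_j}\zeta\|_2^2\lesssim\frac{mH^2}n\times\begin{cases}\lambda_j^{-2},&\lambda_j>\Lambda,\\1,&\lambda_j=\Lambda.\end{cases}$$

Now average $H^2$ using (16). We omit a factor $CZ^3$ when $m\le3$, and a factor $(Cm\ell^3)^m$ otherwise. If $\lambda_j>\Lambda$, the standard deviation of the term is at most
$$\frac{\lambda_2^{m-2}}{\sqrt n\,\lambda_j}\prod_{i<j}a(\lambda_i)\prod_{i>j}b(\lambda_i)\le\sigma.$$
For $j>1$, this inequality uses $a(\lambda_1)/\lambda_j\le a(\lambda_j)/\lambda_1$ and $a\le b$.

If $\lambda_j=\Lambda$, then $b(\lambda_i)=a(\lambda_i)$ for all $i\ge j$, and the bound is $n^{-1/2}\beta/a(\Lambda)$. Summing over the fewer than $2^m$ sets $S$ completes the proof. ∎

### 4.5 Summing over frequencies

**Lemma 8.**

(a) For $m=2,3$, $\ \sum_{\mathcal A_m}\min(\beta,\sigma)\lesssim\delta_m$.

(b) For $m\ge4$, $\ \max_{\mathcal A_m}\min(\beta,\sigma)\le\delta_m+\ell^{-16(m-2)}K^{-2-2s}$.

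(c) There is $c>0$ such that $\rho_m\ge\min(\rho_3,\rho_*)+cm$ for all $m\ge4$.

*Proof.* Consider decreasing tuples. Both $\beta$ and $\sigma$ decrease geometrically as $\lambda_1$ runs through the levels above $\lambda_2$. So it suffices to treat $\lambda_1=\lambda_2=\lambda\le K$. Put $x=\lambda/K_m$ and $D=\prod_{i\ge3}(\lambda/\lambda_i)\ge1$. Direct substitution gives
$$\beta=\delta_m\,x^{-2-ms}D^{1+s},\qquad\sigma=\delta_m\,x^{(m-1)d/2-2}D^{1-d/2}.\tag{17}$$
For $t_0=2(s+1)/(2s+d)\in(0,1)$, the powers of $D$ cancel in
$$\beta^{1-t_0}\sigma^{t_0}=\lambda^{m-2-t_0d/2}\Lambda^{-m(1+s)}=:\gamma_m(\lambda).\tag{18}$$

(a) If $m=2$ then $D=1$. If $m=3$ then $D$ runs through powers of two. Since $d\ge5$, the sum of $\sigma$ over $x\le1$ is $O(\delta_m)$.

For $x>1$, note that $t_0d/2>1$, so the exponent of $\lambda$ in (18) is negative. For $t$ slightly larger than $t_0$, the expression $\beta^{1-t}\sigma^t$ therefore has negative exponents in both $x$ and $D$. Its sum is $O(\delta_m)$.

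(b) If $x\le1$, then $\sigma\le\delta_m$. Otherwise $K_m<\lambda\le K$. Since $\gamma_m$ is a power function,
$$\min(\beta,\sigma)\le\max\{\gamma_m(K_m),\gamma_m(K)\}.$$
Here $\gamma_m(K_m)=\delta_m$ and $\gamma_m(K)=(K/\Lambda^{1+s})^{m-2}\gamma_2(K)$. Since $K\le K_2$, (17) gives $\sigma(K,K)\le\beta(K,K)$. Hence $\gamma_2(K)\le K^{-2-2s}$.

(c) The exponent $\rho_m=(2+ms)/(2s+d-d/m)$ grows linearly in $m$. So it suffices to prove $\rho_m>\min(\rho_3,\rho_*)$ for each $m\ge4$. If $s\ge2/(2m-3)$, then
$$\frac{\rho_m}{\rho_3}>\frac{2+ms}{2+3s}\cdot\frac{2m}{3(m-1)}\ge1,$$
because the last inequality is equivalent to $(m-3)((2m-3)s-2)\ge0$. Otherwise
$$\frac{s^2}{(1+s)^2}<\frac4{(2m-1)^2}<\frac1{2m}<\frac d{m(2s+d)}.$$
Using $2+ms\ge2+4s$, we then get
$$\frac{\rho_m}{\rho_*}\ge\frac{1-s^2/(1+s)^2}{1-d/(m(2s+d))}>1.\qquad∎$$

### 4.6 Proof of the upper bound and of Theorem 2

Write
$$\tilde F-F(\theta)=\langle\Phi(\hat\theta),\theta_n-\theta\rangle+\mathrm{Rem}.$$
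By Lemmas 6 and 7, on $\mathcal E$,
$$\mathbb E\big[|\mathrm{Rem}|\,\big|\,\hat\theta\big]\lesssim K^{-2-2s}+\frac1n+\sum_{m=2}^M\kappa_m\sum_{\mathcal A_m}\Big(\min(\beta,\sigma)+\frac{\beta}{\sqrt n\,a(\Lambda)}\Big).$$

For $m\ge4$ we have $\kappa_m|\mathcal A_m|\le\ell^{7m}$ and $\ell^{7m-16(m-2)}\le\ell^{-m}$. By (15), the last summands total $O(Z^3\ell^2a(\Lambda)n^{-1/2})$. By Lemma 8(c),
$$\sum_{m\ge4}\ell^{7m}\delta_m=o(\delta_3+n^{-\rho_*}).$$
Lemma 8(a,b) and (13) now give, uniformly in $\theta$,
$$\mathbb E\big[|\mathrm{Rem}|\mathbf 1_{\mathcal E}\big]\lesssim\delta_2+\delta_3+n^{-\rho_*}\ell^{32(s+1)}+o(n^{-1/2}).\tag{19}$$
The linear term is conditionally centred with variance $O(1/n)$. After clipping, $\mathcal E^c$ contributes $O(1/n)$. This proves the upper bound of Theorem 1.

The condition $d<d_*(s)$ says exactly that $\rho_2,\rho_3,\rho_*>1/2$. In that case (19) is $o(n^{-1/2})$. By continuity, $\Phi(\hat\theta)\to\Phi(\theta)$ uniformly, in probability. The conditional Chebyshev inequality then gives
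$$\tilde F-F(\theta)=\langle\Phi(\theta),\theta_n-\theta\rangle+o_P(n^{-1/2}).$$
Average $\tilde F$ with the version in which the two halves are exchanged. The ordinary central limit theorem gives the limit in Theorem 2. The variances of the components of $\Phi(\hat\theta)$ under $\hat\theta$ estimate the limiting variance consistently.

The claim for $d>d_*(s)$ follows from the lower bound, which we prove next.

## 5. Lower bounds

### 5.1 Radial perturbations

Place $Q\asymp r^{-d}$ disjoint balls of radius $r$ in $(0,1)^d$, and let $|B|$ be their common volume. In the ball with centre $x_c$, use the coordinate $v=(|x-x_c|/r)^d$. Under normalized Lebesgue measure, $v$ is uniform on $[0,1]$.

A *profile* is a smooth function $U$, supported in a fixed compact subinterval of $(0,1)$, with $|U'|\le1/2$. It defines the density $1+U'(v)$ on a ball. This leaves the mass of the ball unchanged, and gives $v$ the distribution function $\mathrm{id}+U$. Outside the balls all densities equal $1$.

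Suppose that, for some $N\ge1$,
$$\|U^{(k+1)}\|_\infty\le C_k\,\epsilon\,(r/N)^sN^k\qquad(k\ge0).\tag{20}$$
Then the $k$-th derivatives of the perturbation are $O(\epsilon(r/N)^{s-k})$, so its $C^s$ norm is $O(\epsilon)$. All profiles below are sums of at most two such functions. For a small fixed $\epsilon$, the resulting densities lie in $\mathcal P$.

Let $p$ have profile $U_c$ in ball $c$, and let $q$ have profile $V$ in every ball. Consider the map that rearranges each ball radially and increasingly, and is the identity elsewhere. It is smooth, has the form $\mathrm{id}+\nabla u$ with $u$ periodic, and has positive definite Jacobian. It is therefore optimal. With $R(v)=v^{1/d}$, we obtain
$$F(p,q)=r^2|B|\sum_c\mathcal C(U_c,V),\qquad\mathcal C(U,V)=\int_0^1\big(R\circ(\mathrm{id}+U)^{-1}-R\circ(\mathrm{id}+V)^{-1}\big)^2.\tag{21}$$

Fix a smooth $G\ge0$, compactly supported in $(0,1)$, with $G=1$ on $[1/4,3/4]$. For small $t$ put
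$$\mathcal C_0(t)=\mathcal C(tG,0)=\int(R(v+tG)-R(v))^2(1+tG')\,dv.$$
Differentiate, and integrate the term $\int(R(v+tG)-R(v))^2G'$ by parts. This gives
$$\mathcal C_0'(t)=2\int(R(v+tG)-R(v))R'G,\qquad \mathcal C_0^{(m)}(0)=2\int R^{(m-1)}R'G^m\ne0\quad(m\ge2).\tag{22}$$
The last integral is nonzero because every derivative of $R$ has a strict constant sign.

**The term $n^{-1/2}$.** Fix $r$, take $q=1$, and give $p$ the profile $tG$ in every ball. By (22), $\mathcal C_0'(t_1)>0$ for a small fixed $t_1>0$. Le Cam's two-point bound for $t_1$ and $t_1+cn^{-1/2}$ gives
$$\mathcal R_n\gtrsim n^{-1/2}.\tag{23}$$

### 5.2 A testing lemma

**Lemma 9.** Let $r\le1/\Lambda$, and fix a profile $V$. Let $\pi_0,\pi_1$ be finitely supported laws on profiles, each giving mass at least $1/2$ to $U=0$. Assume that:

1. $\|U'\|_\infty,\|V'\|_\infty\le C\epsilon r^s$ for all profiles involved;
2. for every $k<m$, the functions $\mathbb E_{\pi_i}[U'(v_1)\cdots U'(v_k)]$ agree for $i=0,1$.

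There is a constant $C_1$ such that the following holds for small $\epsilon$. If
$$Q\,(C_1\epsilon^2nr^{d+2s})^m/m!\le1/C_1,\tag{24}$$
then
$$\mathcal R_n\gtrsim\Delta_n:=r^2\,\big|\mathbb E_{\pi_0}\mathcal C(U,V)-\mathbb E_{\pi_1}\mathcal C(U,V)\big|.$$

*Proof.* Draw the $U_c$ independently from $\pi_i$. The numbers of observations in the balls have the same law under both priors and are independent of the profiles. Given these counts, the balls are independent.

In a ball with $\nu$ observations, the likelihood relative to the uniform law is
$$\mathsf L_i=\mathbb E_{\pi_i}\prod_{k=1}^\nu(1+U'(v_k))\ge\tfrac12.$$
Expand the product. Terms indexed by different subsets are orthogonal, since $\int U'=0$. Therefore
$$\int(\sqrt{\mathsf L_0}-\sqrt{\mathsf L_1})^2\le\frac12\int(\mathsf L_0-\mathsf L_1)^2\le2\sum_{k\ge m}\binom\nu k(C\epsilon r^s)^{2k}.$$

We have $\mathbb E\binom\nu k\le(n|B|)^k/k!$. Also $y=n|B|(C\epsilon r^s)^2\le1$ for small $\epsilon$. By subadditivity over the balls, the squared Hellinger distance between the two mixtures is at most $2eQy^m/m!$. Under (24), their total variation distance is at most $1/2$.

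By (21), the prior means of $F$ differ by at least $c\Delta_n$. Since $\mathcal C(U,V)\lesssim r^{2s}$, the prior standard deviations of $F$ are $O(r^{2+2s+d/2})=o(n^{-1/2})$. Le Cam's inequality, applied to the two means, shows that every estimator has average risk at least $c\Delta_n-o(n^{-1/2})$ under one of the priors. Combine this with (23). ∎

### 5.3 The terms $\delta_2$ and $\delta_3$

Let $m\in\{2,3\}$, $r=1/K_m$, $\tau=\epsilon r^s$ and $V=0$. Under $\pi_i$, let $U=0$ with probability $1/2$. Otherwise let $U=j\tau G$, where $j$ is $\mathrm{Bin}(m,1/2)$ conditioned on $j\equiv i\pmod2$.

The moments of order below $m$ agree, because $\sum_j(-1)^j\binom mjj^k=0$ for $k<m$. Since $r^{-d}(nr^{d+2s})^m=1$, (24) holds for small $\epsilon$. By (22),
$$\Delta_n=2^{-m}r^2\Big|\sum_{j=0}^m(-1)^j\binom mj\mathcal C_0(j\tau)\Big|\asymp r^2\tau^m\asymp\delta_m.$$

### 5.4 The term $n^{-\rho_*}$

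We give both densities a fine oscillation, and let a coarse perturbation shift one of them by a random number of half-periods. The cost depends on whether the two oscillations end up in phase, and the data cannot determine this.

Set
$$r=1/\Lambda,\qquad J=\lceil\log n\rceil,\qquad\tau=\epsilon r^s/J,\qquad N=\pi/\tau,\qquad\eta=\epsilon(r/N)^s/N.$$
Let $w(v)=w_0(v)\cos(Nv)$, where $w_0$ is smooth, not identically zero, and supported in $I=[1/3,2/3]$. Take $V=\eta w$, which satisfies (20).

Under $\pi_i$, let $U=0$ with probability $1/2$. Otherwise let
$$U=j\tau G+(-1)^{i+j}\eta w,\qquad j\sim\mathrm{Bin}(J,1/2).$$

*The priors cannot be distinguished.* A product of $k$ values of $U'$ has the form $A_0(j)+(-1)^{i+j}A_1(j)$. Here $A_0,A_1$ are polynomials that do not depend on $i$, and $\deg A_1<k$. The second part has mean zero for $k<J$. So the assumptions of Lemma 9 hold with $m=J$. Condition (24) holds for large $n$, since $nr^{d+2s}=1$, $Q\le n$ and $n/J!\to0$.

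*The costs differ.* Fix $j$, and put $t=j\tau\le\epsilon r^s$ and $\omega=(-1)^{i+j}$. All estimates below are uniform in $j$. Since $G=1$ on $I$, and $\mathrm{id}+\omega\eta w$ maps $I$ onto itself,
$$\mathrm{id}+U=(\mathrm{id}+tG)\circ(\mathrm{id}+\omega\eta w).$$
Define
$$z_\omega=R\circ(\mathrm{id}+\omega\eta w)^{-1}-R,\qquad e=R\circ(\mathrm{id}+tG)^{-1}-R.$$
The function $z_\omega$ is supported in $I$. The function $e$ and each of its derivatives are $O(t)$. The factorization gives
$$\mathcal C(U,V)=\int\big(e(y)+z_\omega(y-t)-z_1(y)\big)^2dy,\qquad\int e^2=\mathcal C_0(t).\tag{25}$$

First consider the cross terms with $e$. Let $\tilde e$ be $e$ or $e(\cdot+t)$, and let $E$ be a primitive of $\tilde e$. A change of variables and an integration by parts give
$$\int_I\tilde e\,z_\omega=-\int_I\big[E(v+\omega\eta w)-E(v)\big]R'(v)\,dv=-\omega\eta\int_I\tilde eR'w+O(t\eta^2).$$
Repeated integration by parts shows that $\int\tilde eR'w=O(tN^{-k})$ for every fixed $k$. Since $\eta\ge\epsilon N^{-2-s}$ and $t\to0$, the cross terms are $o(\eta^2)$.

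Next, $\eta N\to0$, so $z_\omega=-\omega\eta R'w+o(\eta)$ uniformly. Since $Nt=j\pi$ and $t\to0$,
$$z_\omega(y-t)=-(-1)^i\eta R'(y)w(y)+o(\eta).$$
Substituting in (25) gives
$$\mathcal C(U,V)=\mathcal C_0(j\tau)+(1-(-1)^i)^2\,\eta^2\int(R'w)^2+o(\eta^2).$$

The law of $j$ is the same under both priors, and $\int(R'w)^2\to\frac12\int(R'w_0)^2>0$. Hence
$$\Delta_n\asymp r^2\eta^2\asymp(r^{1+s}/J)^{2+2s}\asymp n^{-\rho_*}(\log n)^{-2(s+1)}.$$

In every construction $q$ is the same under both hypotheses. This completes the proofs of Theorems 1 and 2. ∎

## 6. Proof of Corollary 3

(a) The upper bound follows from Theorem 1 and $|\sqrt x-\sqrt y|\le\sqrt{|x-y|}$.

For the lower bound, use the priors of §5.3 with $m=2$. On their support, $W_2\le C\sqrt{\delta_2}$. After clipping an estimator $\hat W$ to $[0,C\sqrt{\delta_2}]$, we have
$$|\hat W^2-F|\le2C\sqrt{\delta_2}\,|\hat W-W_2|.$$
By the proof of Lemma 9 and $\delta_2\ge n^{-1/2}$, the left side has mean at least $c\delta_2$ under one of the priors.

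(b) Reflect the densities evenly in each coordinate to obtain densities on $(\mathbb R/2\mathbb Z)^d$. For $s\le1$ they remain $s$-Hölder. Samples from them are obtained by attaching random signs to the coordinates.

Reflection preserves $W_2$. Indeed, folding is 1-Lipschitz, and a coupling on the cube lifts without increasing its cost if both points receive the same signs. After rescaling, the upper bound follows from Theorem 1.

The constructions of Section 5 lie inside the cube and have the same optimal maps there. So the lower bounds are unchanged. ∎
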